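\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\def\sF{\mathscr F}\def\N{{\mathrm N}}\def\Q{{\mathbb Q}}\def\E{{\mathbb E}}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fd{\mathfrak d}
\def\fe{\mathfrak e}\def\ff{\mathfrak f}\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\fr{\mathfrak r}\def\fs{\mathfrak s}\def\fu{\mathfrak u}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\ps#1{\sideset{}{^*}\sum_{\substack{#1}}}
\def\sy#1#2{\Bigl(\frac{#1}{#2}\Bigr)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title[Hecke $L$-functions of fixed order]{Non-vanishing in the Complete Family of
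Hecke $L$-Functions of Fixed Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field containing the $n$-th roots of unity, where $n\ge3$. We study
all Hecke characters of $K$ of order $n$, arranged by conductor. For odd $n$ we prove an
asymptotic formula, with a power saving, for the first moment of $L(1/2,\chi)$. For every
$n$ we show that $L(1/2,\chi)\ne0$ for a positive proportion of these characters. Both
results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}

Chowla \cite{Ch} conjectured that $L(1/2,\chi)\neq0$ for every quadratic Dirichlet
character $\chi$. \"Ozl\"uk and Snyder \cite{OS} obtained a proportion $15/16$ of
non-vanishing under the Generalized Riemann Hypothesis (GRH), and Soundararajan \cite{So}
obtained $7/8$ unconditionally from two mollified moments. For characters of order
$n\ge3$ the root numbers are Gauss sums, and less is known.

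This paper concerns the family $\sF$ of all Hecke characters of order exactly $n$ of a
number field $K$ that contains the $n$-th roots of unity. Let $q(\chi)$ be the norm of the
conductor of $\chi$, and put $\sF(X)=\{\chi\in\sF:q(\chi)\le X\}$. Up to a bounded factor,
each conductor is a product of $n-1$ square-free ideals, one for each non-trivial power of
the residue symbol. Accordingly, $\sF(X)$ has size $\asymp X(\log X)^{n-2}$.

Most earlier work treats the residue symbols $\chi_\fa$ with $\N\fa\le X$, of which there
are only $O(X)$. Friedberg, Hoffstein and Lieman \cite{FHL} and Diaconu \cite{Di} computed
weighted first and second moments for them. Luo \cite{Luo}, for $n=3$, and Blomer,
Goldmakher and Louvel \cite{BGL}, in general, found $\gg X^{1-\eps}$ non-zero central values.
A positive proportion within these thin families was reached by David, de Faveri, Dunn and
Stucky \cite{DFDS} for $n=3$, by Castillo, de Faveri and Dunn \cite{CFD} for $n=4$, and by
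Diaconu, Ion, Pa\c sol and Popa \cite{DIPP} whenever $K$ contains the $2n$-th roots of unity.

For the complete family over such fields, the results known to us have $n=3$. Over
$\Q(\sqrt{-3})$, G\"ulo\u glu \cite{Gu} evaluated the first moment, and G\"ulo\u glu and
Yesilyurt \cite{GY} obtained a positive proportion of non-vanishing under GRH. De Faveri
\cite{dF} bounded the cubic second moment by $X^{1+\eps}$, and pointed out that the ordering
by conductor, though the natural one, has been little studied because of its difficulty.
Cubic characters over $\Q$ and over function fields are treated in \cite{BY} and \cite{DFL}.

We prove the following two results.

\begin{theorem}\label{thm:first}
Let $n\ge3$ be odd, and let $\Phi\ge0$ be a non-zero smooth function with compact support
in $(0,\infty)$. There is a polynomial $\mathcal P$ of degree $n-2$, with positive leading
coefficient, such that
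\[
\sum_{\chi\in\sF}L(1/2,\chi)\,\Phi\Bigl(\frac{q(\chi)}X\Bigr)
=X\mathcal P(\log X)+O(X^{1-\delta}),\qquad \delta=10^{-7}n^{-4}.
\]
\end{theorem}

\begin{theorem}\label{thm:prop}
Let $n\ge3$. There is $c=c(K,n)>0$ such that, for all large $X$,
\[
\#\{\chi\in\sF(X):L(1/2,\chi)\ne0\}\ge c\,\#\sF(X).
\]
\end{theorem}

The conductor-discriminant formula turns Theorem \ref{thm:prop} into a statement on fields.

\begin{cor}
Let $n$ be an odd prime. Order the cyclic extensions of $K$ of degree $n$ by discriminant.
A positive proportion of them have a non-trivial character $\chi$ with $L(1/2,\chi)\ne0$.
\end{cor}

Proofs of the Riemann hypothesis for Hecke $L$-functions have very recently been announced
in the preprints \cite{Liu,ERH}. They would give another route to results of this kind. We
make no use of them, and need nothing about zeros beyond the prime ideal theorem.

The difficulty in Theorem \ref{thm:first} is that, for $n\ge5$, all the factors of the
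conductor can be short, and the root number couples them. We let the lengths in the
approximate functional equation depend on the sizes of these factors. One of the two sums
is bounded by H\"older's inequality with fractional exponents and the large sieve of
\cite{HB,BGL}. In the other, the coupling provides cancellation. Conjugate factors are not
coupled, and for them we use the factorization of the root number together with the large
sieve, as in \cite{Gu}.

We also need cancellation in sums of Gauss sums, uniformly in a twisting character.
Estimates of this kind usually come from metaplectic forms \cite{Pa}. A weak one suffices
here, and we prove it directly. The proof amplifies by $n$-th powers of primes, a device
taken from \cite{OAI}. Theorem \ref{thm:prop} follows the plan of \cite{So,DFDS}, with a
mollified second moment bound that is uniform in a twist of large conductor.

\section{Preliminary}

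\subsection{Notation}
Ideals are non-zero and integral, $\fp$ denotes a prime, and $\N\fa\sim A$ means
$A<\N\fa\le2A$. The small number $\eps>0$ may change from line to line. Implied constants
may depend on $K$, $n$, $\Phi$ and $\eps$. A \emph{weight} is a smooth function $w$
supported in $[1/2,2]$, and $\|w\|$ is its $C^k$-norm for a sufficiently large $k=k(K)$. We
fix a weight $\omega\ge0$ with $\sum_{k\ge0}\omega(y/2^k)=1$ for $y\ge1$.

Hecke characters have finite order and are viewed as characters of the id\`ele class group.
Their values on ideals are always those of the primitive character. Since $K$ is totally
complex, the function $q(\chi)^{s/2}G(s)L(s,\chi)$, with
$G(s)=|D_K|^{s/2}((2\pi)^{-s}\Gamma(s))^{[K:\Q]/2}$, satisfies the usual functional equation.
We write $W(\chi)$ for the root number. For $\chi\ne1$ and $Y>0$ we have
\cite[Theorem 5.3]{IK}
\begin{equation}\label{afe}
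\begin{gathered}
L(1/2,\chi)=P(\chi,Y)+W(\chi)P(\bar\chi,q(\chi)/Y),\\
P(\chi,Y)=\sum_\fm\frac{\chi(\fm)}{\N\fm^{1/2}}V\Bigl(\frac{\N\fm}Y\Bigr),\qquad
V(y)=\frac1{2\pi i}\int_{(2)}\frac{G(\frac12+u)}{G(\frac12)}e^{u^2}y^{-u}\frac{du}u.
\end{gathered}
\end{equation}
Here $V$ is real, decays rapidly, and satisfies $V(y)=1+O(y^{1/4})$. For $\lambda\ne1$ and
$H>0$, the functional equation also gives the Poisson formula
\begin{equation}\label{poisson}
\sum_\fh\lambda(\fh)\,\omega\Bigl(\frac{\N\fh}H\Bigr)=\frac{HW(\lambda)}{q(\lambda)^{1/2}}
\sum_\fu\bar\lambda(\fu)\,\dot\omega\Bigl(\frac{H\N\fu}{q(\lambda)}\Bigr),
\end{equation}
where, with $\tilde\omega$ the Mellin transform of $\omega$ and any $\sigma>0$,
\[
\dot\omega(y)=\frac1{2\pi i}\int_{(\sigma)}\tilde\omega(1-z)\frac{G(z)}{G(1-z)}y^{-z}dz.
\]
In particular, the left side of \eqref{poisson} is $O(q(\lambda)^{1/2+\eps})$.

\subsection{Residue Symbols}
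Fix a finite set $S$ of primes, containing those that divide $n$ or the different, such
that the $S$-integers have class number one. Let $I$ be the set of ideals prime to $S$, and
write $\fm'$ for the largest divisor of $\fm$ in $I$. A star restricts a sum to square-free
ideals of $I$. The characters $\xi$ with $\xi^n=1$ that are unramified outside $S$ form the
dual $\widehat R$ of a finite quotient $R$ of a ray class group. Let $[\fa]\in R$ be the
class of $\fa\in I$.

The $n$-th power residue symbol extends to Hecke characters $\chi_\fa$, $\fa\in I$, with
the following properties (see \cite{FHL}, \cite[\S2]{BGL} and \cite[\S2]{dF}).
\begin{enumerate}
\item $\chi_{\fa\fb}=\chi_\fa\chi_\fb$ and $\chi_\fa^n=1$.
\item $\chi_\fp$ is unramified outside $S\cup\{\fp\}$, and has order $n$ on the local units
at $\fp$.
\item The components of $\chi_\fa$ at $S$ depend only on $[\fa]$. Indeed, $\chi_\fa$ is
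defined as the Kummer character of an element whose class in
$\prod_{v\in S}K_v^\times/K_v^{\times n}$ is determined by $[\fa]$.
\item $\chi_\fa(\fb)=\alpha([\fa],[\fb])\chi_\fb(\fa)$ for coprime $\fa,\fb\in I$, where
$|\alpha|=1$, and $\alpha=1$ if either class is trivial.
\end{enumerate}
For $\fa,\fb\in I$ and an integer $j$, put $(\fa/\fb)^j=\chi_\fa(\fb)^j$ if $(\fa,\fb)=1$,
and $(\fa/\fb)^j=0$ otherwise. Once classes are fixed, (4) lets us turn any such symbol
upside down. Conditions on classes are detected by the characters $\rho\in\widehat R$.

\begin{lem}[{\cite[Theorem 1.3]{BGL}}]\label{ls}
Let $n\nmid j$ and $\Delta(A,B)=A+B+(AB)^{2/3}$. Then
\[
\ps{\N\fa\le A}\Bigl|\ps{\N\fb\le B}b_\fb\sy\fa\fb^j\Bigr|^2
\ll(AB)^\eps\Delta(A,B)\sum_\fb|b_\fb|^2 .
\]
\end{lem}

The statement in \cite{BGL} has $j=1$, and its proof in \cite[\S3]{BGL} treats all $j$
together. For bounded coefficients, the lemma gives
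\begin{equation}\label{bil}
\ps{\N\fa\le A}\ \ps{\N\fb\le B}a_\fa b_\fb\sy\fa\fb^j
\ll(AB)^{1+\eps}\bigl(A^{-1}+B^{-1}+(AB)^{-1/3}\bigr)^{1/2}.
\end{equation}
The last factor is $O(\min(A,B)^{-1/3})$.

\subsection{The family $\sF$}
For $\fp\notin S$, the characters of the local units of order dividing $n$ form a cyclic
group of order $n$. By (2), every $\chi$ with $\chi^n=1$ is therefore uniquely of the form
\begin{equation}\label{family}
\chi=\xi\prod_{j=1}^{n-1}\chi_{\fc_j}^j,\qquad \xi\in\widehat R,\quad
\fc_1\cdots\fc_{n-1}\in I\text{ square-free}.
\end{equation}
We call $(\xi,[\fc_1],\dots,[\fc_{n-1}])$ the \emph{type} of $\chi$. We have
\[
q(\chi)=q_S\N(\fc_1\cdots\fc_{n-1}),\qquad
\chi(\fm)=\chi(\fm/\fm')\,\xi(\fm')\prod_j\sy{\fc_j}{\fm'}^j,
\]
where $q_S$ and $\chi(\fm/\fm')$ depend on $\chi$ only through its type. In particular,
\begin{equation}\label{count}
\#\sF(X)\ll X(\log X)^{n-2}.
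\end{equation}

\subsection{Gauss Sums}
Suppose that $\lambda_1,\lambda_2$ have conductors $\ff_1,\ff_2$ with $(\ff_1',\ff_2')=1$.
The root number is a product of local constants, and their behaviour under unramified twists
\cite[\S3]{Ta} gives
\begin{equation}\label{twist}
W(\lambda_1\lambda_2)=\kappa\,W(\lambda_1)W(\lambda_2)\lambda_1(\ff_2')\lambda_2(\ff_1'),
\end{equation}
where $|\kappa|=1$ and $\kappa$ depends only on the components at $S$. For square-free
$\fc\in I$ and $n\nmid j$, define the normalized Gauss sum $g_j(\fc)=W(\chi_\fc^j)$. By
\eqref{twist}, (3) and (4),
\begin{equation}\label{root}
g_j(\fd\fc)=\kappa\,g_j(\fd)g_j(\fc)\sy\fd\fc^{2j},\qquad
W(\chi)=\kappa\prod_jg_j(\fc_j)\prod_{i<j}\sy{\fc_i}{\fc_j}^{i+j}.
\end{equation}
The first $\kappa$ depends only on $j,[\fd],[\fc]$, and the second only on the type of
$\chi$. Thus $\fc_i$ and $\fc_j$ are coupled in $W(\chi)$ unless $i+j=n$.

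\section{Second Moment}

We record two consequences of the large sieve. In both, $n\nmid j$.

\begin{lem}\label{high}
For bounded $a_\fc$ and a fixed integer $k\ge1$,
\[
\ps{\N\fm\le M}\Bigl|\ps{\N\fc\le C}a_\fc\sy\fc\fm^j\Bigr|^{2k}
\ll_k(MC)^\eps C^k\Delta(M,C^k).
\]
\end{lem}

\begin{proof}
The $k$-th power of the inner sum is a sum over ideals $\fe\fb$ of norm at most $C^k$, with
$\fe$ square-full, $\fb$ square-free, and coefficients $O(C^\eps)$. For fixed $\fe$, Lemma
\ref{ls} bounds its $\ell^2$-norm in $\fm$ by $(MC)^\eps(C^k\Delta(M,C^k)/\N\fe)^{1/2}$. Now
sum over $\fe$.
\end{proof}

\begin{lem}\label{ms}
Let $\psi$ be a Hecke character whose conductor $\ff$ divides $\fq$, and let $w$ be a
weight. Then
\[
\sum_{\substack{\fu\in I,\ \N\fu\le U\\ \psi\chi_\fu^j\ne1}}
\Bigl|\ps{(\fc,\fq)=1}\psi(\fc)\sy\fu\fc^jw\Bigl(\frac{\N\fc}C\Bigr)\Bigr|^2
\ll\|w\|^2(CU\N\fq)^\eps\,CU\,q(\psi)^{1/2}.
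\]
\end{lem}

\begin{proof}
Put $\lambda=\psi\chi_\fu^j$. The generating series of the inner sum is
$L(z,\lambda)/L(2z,\lambda^2)$, with the Euler factors at $S$ and at $\fq\fu$ removed. By
Mellin inversion on the line $\operatorname{Re}z=1/2+\eps$, it suffices to show there that
\[
\sum_\fu|L(z,\lambda)|^2\ll|z|^{O(1)}(U\N\fq)^\eps Uq(\psi)^{1/2}.
\]
Write $\fu=\fu_0\fu_1$, where $\fu_1$ is the product of the primes $\fp\nmid\ff$ that divide
$\fu$ exactly once. Fix $\fu_0$ and put
\[
U_1=U/\N\fu_0,\qquad Q=q(\psi)\prod_{\fp\mid\fu_0,\ \fp\nmid\ff}\N\fp,
\]
so that $q(\lambda)\ll QU_1$. Apply the approximate functional equation at $z$, and write its
cut-off functions as Mellin integrals. This bounds $L(z,\lambda)$ in terms of sums
$\sum\lambda(\fm)\N\fm^{-s}$ with $\operatorname{Re}s=1/2+O(\eps)$, of a length
$N=(QU_1)^{1/2+\eps}|z|^{O(1)}$ that does not depend on $\fu_1$. As in the previous proof,
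Minkowski's inequality removes the square-full part and the $S$-part of $\fm$. Lemma
\ref{ls} then bounds the sum over $\fu_1$ by
\[
(U_1N)^\eps\Delta(U_1,N)\ll|z|^{O(1)}(QU)^\eps U_1Q^{1/2}.
\]
Finally $\sum_{\fu_0}Q^{1/2}/\N\fu_0\ll q(\psi)^{1/2+\eps}$, because $\fu_0$ is square-full
away from $\ff$.
\end{proof}

\section{Sums of Gauss Sums}

\begin{prop}\label{gauss}
Suppose that $n\nmid2j$, and let $\psi,\fq,w$ be as in Lemma \ref{ms}. Then
\[
\ps{(\fc,\fq)=1}g_j(\fc)\psi(\fc)\,w\Bigl(\frac{\N\fc}C\Bigr)
\ll\|w\|\,\N\fq^\eps q(\psi)^{1/4}C^{1-\frac1{6n}+\eps}.
\]
\end{prop}

\begin{proof}
We may assume that $\|w\|=1$, that $C$ is large, and that $\fc$ runs over one class of $R$.
Let $B(\fh)$ be the sum with the factor $(\fc/\fh)^{-j}$ inserted, and put
\[
H=C^{1/3},\qquad T=\sum_{\fh\in I}\omega(\N\fh/H)\,|B(\fh)|^2 .
\]
We have $B(\fp^n)=B(1)+O(C/\N\fp)$. Moreover $\omega(\N\fp^n/H)\ge1/2$ for
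$\gg H^{1/n}/\log H$ primes $\fp$. Hence
\[
|B(1)|^2\ll TH^{-1/n}\log H+C^2H^{-2/n},
\]
and it is enough to prove that $T\ll\N\fq^\eps q(\psi)^{1/2}C^{2+\eps}$.

Open the square, and write the two variables as $\fd\fa$ and $\fd\fb$ with $(\fa,\fb)=1$. The
terms with $\N\fd>H$ contribute $\ll H\sum_\fd(C/\N\fd)^2\ll C^2$. In the other terms
$\fa\fb\ne1$, and $[\fa]=[\fb]$ is determined by $\fd$. The character
$\lambda=\chi_\fa^{-j}\chi_\fb^j$ has trivial components at $S$ and conductor $\fa\fb$. By
\eqref{twist} and (4),
\[
W(\lambda)=\kappa\,\overline{g_j(\fa)}\,g_j(\fb),
\]
with $\kappa$ depending only on $[\fa]$.

We sum $\lambda(\fh)$ over $\fh$ prime to $\fd$ and to $S$. Remove this condition by
M\"obius inversion over $\fe\mid\fd\prod_{\fp\in S}\fp$, and apply \eqref{poisson}. The dual
sum may be cut off at
\[
\N\fu\le U=C^{2+\eps}\N\fe/(H\N\fd^2).
\]
By \eqref{root}, the factor $W(\lambda)$ cancels the Gauss sums in
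$g_j(\fd\fa)\overline{g_j(\fd\fb)}$. Insert the integral for $\dot\omega$ with
$\sigma=\eps$. For given $\fd$, $\fe$ and $z$, we are left with
\[
\frac{C^\eps H}{\N\fe}\sum_{\N\fu\le U}\Bigl|\ps{(\fa,\fb)=1\\(\fa\fb,\fq)=1}
F(\fa)\overline{F(\fb)}\,\N(\fa\fb)^{z-1/2}\Bigr|,
\]
where $\fa,\fb$ lie in a fixed class and
\[
F(\fa)=\psi(\fa)\sy\fd\fa^{2j}\sy{\fe'}\fa^{-j}\sy{\fu'}\fa^j
w\Bigl(\frac{\N(\fd\fa)}C\Bigr).
\]
Powers of $|z|$ are harmless, since $\tilde\omega$ decays rapidly.

Remove $(\fa,\fb)=1$ by M\"obius inversion over $\fk\mid(\fa,\fb)$, and apply the
Cauchy-Schwarz inequality in $\fu$. The resulting sums are those of Lemma \ref{ms}. They
have length $C/\N(\fd\fk)$ and character $\psi_1=\psi\rho\chi_\fd^{2j}\chi_{\fe'}^{-j}$, with
$q(\psi_1)\ll q(\psi)\N\fd$. The lemma omits the $\fu'$ with $\psi_1\chi_{\fu'}^j=1$. This
condition fixes all valuations of $\fu'$ modulo $n/(n,j)\ge3$. So there are $O(U^{1/3})$
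such $\fu'$, and we estimate them trivially. Up to a factor $(C\N\fq)^\eps$, the total for
given $\fd$ and $\fe$ is
\[
\frac{H\N\fd}{C\N\fe}\sum_{\N\fk\le2C}
\Bigl(\frac{UC(q(\psi)\N\fd)^{1/2}}{\N(\fd\fk)}+\frac{U^{1/3}C^2}{\N(\fd\fk)^2}\Bigr)
\ll C^\eps\Bigl(\frac{C^2q(\psi)^{1/2}}{\N\fd^{3/2}}+\frac{HC^{5/3}}{\N\fd}\Bigr).
\]
Summing over $\fe$ and $\fd$ gives the required bound for $T$.
\end{proof}

\section{First Moment}

In this section $n$ is odd. It suffices to prove Theorem \ref{thm:first} for the sum over
all $\chi$ with $\chi^n=1$. Indeed, M\"obius inversion over the divisors of $n$ then changes
$\mathcal P$ only in lower degree, and $\chi=1$ does not occur for large $X$. Put
\[
\eta=\frac1{40n^2},\qquad Z=X^{\eta/9}.
\]

We split the sum into $O(X^\eps)$ \emph{boxes}, by fixing the type of $\chi$ and inserting
$\prod_j\omega(\N\fc_j/C_j)$. The $C_j\ge1$ are powers of $2$ with $\prod C_j\asymp X$.
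Write $C_j\asymp X^{\theta_j}$ with $\theta_j\ge0$ and $\sum\theta_j=1$. Let $\theta_i$ be
the largest of these exponents and $\theta_l$ the next largest. Define
\begin{equation}\label{x}
x=\begin{cases}
(\theta_i+\theta_l)/3&\text{if }\theta_l>\theta_i/2,\\
\max(\theta_l,\theta_i/3)&\text{if }\theta_l\le\theta_i/2\text{ and }\theta_i\le1/2,\\
\max(\theta_l,\eta)&\text{if }\theta_l\le\theta_i/2\text{ and }\theta_i>1/2.
\end{cases}
\end{equation}
Then $\eta\le x\le1/3$. On this box we use \eqref{afe} with $Y=X^{1-0.99x}$. Adding the
boxes, we get
\[
\sum_{\chi^n=1}L(1/2,\chi)\,\Phi(q(\chi)/X)=S_1+S_2+S_3.
\]
Here $S_1$ comes from the terms of $P(\chi,Y)$ with $\N\fm\le X^\eta$, $S_2$ from its
other terms, and $S_3$ from $W(\chi)P(\bar\chi,q(\chi)/Y)$.

For a given box, and any weights $w_j$ with $\|w_j\|\ll X^\eps$, write
\[
\langle F\rangle=\sum_\chi F(\chi)\prod_jw_j(\N\fc_j/C_j),
\]
the sum being over $\chi$ of the given type. Truncate the sums over $\fm$, and then write
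$\Phi$ and $V$ as Mellin integrals to separate the variables. Up to a factor $X^\eps$ and
an error $O(1)$, the contributions of the box to $S_2$ and $S_3$ are bounded by sums
\begin{equation}\label{S23}
\Bigl\langle\sum_{X^\eta<\N\fm\le X^{1-0.98x}}\frac{a(\fm)\chi(\fm)}{\N\fm^{1/2}}\Bigr\rangle,
\qquad
\Bigl\langle W(\chi)\sum_{\N\fm\le X^{0.995x}}\frac{a(\fm)\bar\chi(\fm)}{\N\fm^{1/2}}\Bigr\rangle
\end{equation}
respectively, with $|a(\fm)|\le1$.

We factor $\fm=\fm_1\fm_2^2\fm_3$, where $\fm_1$ and $\fm_2$ are the products of the primes
outside $S$ that divide $\fm$ exactly once and exactly twice. Then $\fm_3'$ is cube-full, so
\begin{equation}\label{cube}
\sum_{\N\fm_3>y}\N\fm_3^{-1/2+\eps}\ll y^{-1/7}.
\end{equation}

\subsection{The main term $S_1$}
Since $Y\ge X^{2/3}$, replacing $V$ by $1$ costs $O(X^{5/6+\eta})$. The boxes then
recombine, and $S_1$ becomes
\[
\sum_{\N\fm\le X^\eta}\frac1{\N\fm^{1/2}}\,\frac1{2\pi i}\int_{(2)}\tilde\Phi(s)X^sD_\fm(s)\,ds,
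\qquad D_\fm(s)=\sum_{\chi^n=1}\frac{\chi(\fm)}{q(\chi)^s}.
\]
Write $\fm=\fs\fm'$ and $\chi=\xi\chi_\fa$, where $\fa=\prod\fc_j^j$. The components of $\chi$
at $S$ depend only on $(\xi,r)\in\widehat R\times R$, where $r=[\fa]$, and they do so
multiplicatively. By (4),
\[
D_\fm(s)=\sum_{\rho\in\widehat R}b_\rho(\fm,s)\prod_{\fp\notin S,\ \fp\nmid\fm}
\Bigl(1+\frac1{\N\fp^{s}}\sum_{j=1}^{n-1}(\rho\chi_{\fm'})^j(\fp)\Bigr),
\]
where
\[
b_\rho(\fm,s)=\frac1{|R|}\sum_{\xi,r}\bar\rho(r)\,\xi(\fm')\,\alpha(r,[\fm'])\,\chi(\fs)\,q_S^{-s}.
\]
The Euler product is $\prod_jL(s,(\rho\chi_{\fm'})^j)$ times a function that is holomorphic
and $O(\N\fm^\eps)$ for $\operatorname{Re}s\ge3/4$. Move the contour to
$\operatorname{Re}s=3/4$. By the convexity bound, the new integrals contribute
$O(X^{3/4+n\eta})$.

The residue at $s=1$ is $X\mathcal P_\fm(\log X)$, where $\mathcal P_\fm$ has degree at most
$n-2$ and coefficients $O(\N\fm^\eps)$. It vanishes unless $(\fm')^j$ is an $n$-th power for
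some $1\le j<n$. As $n$ is odd, this forces $\fm=\fm_3$. By \eqref{cube},
\begin{equation}\label{S1}
S_1=X\mathcal P(\log X)+O(X^{1-\eta/7+\eps}),\qquad
\mathcal P=\sum_\fm\N\fm^{-1/2}\mathcal P_\fm .
\end{equation}

The pole has order $n-1$ only if $\rho=1$ and $\fm'$ is an $n$-th power. In that case the
coefficient of degree $n-2$ in $\mathcal P_\fm$ is a positive multiple of
$\sum_{\xi,r}\chi(\fs)q_S^{-1}$. This sum is positive for $\fs=1$, and it is always
non-negative. To see this, note that $q_S^{-1}$ is a non-negative combination of the
indicator functions of subgroups of $\widehat R\times R$, namely those on which the $S$-part
of the conductor divides a given ideal. Also $\chi(\fs)$ is a character of a subgroup,
extended by zero. Hence $\mathcal P$ has degree $n-2$ and positive leading coefficient.

\subsection{Estimate of $S_2$}
We first dispose of the ideals $\fm$ with $\fm_1$ small.

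\begin{lem}\label{small}
Let $|a(\fm)|\le1$ be supported on $X^\eta<\N\fm\le X$ with $\N\fm_1\le Z$. Then, summing
over $\chi$ in a box,
\[
\sum_\chi\Bigl|\sum_\fm\frac{a(\fm)\chi(\fm)}{\N\fm^{1/2}}\Bigr|\ll X^{1+\eps}Z^{-1/14}.
\]
\end{lem}

\begin{proof}
By \eqref{cube}, the terms with $\N\fm_3>Z^4$ give $O(X^{1+\eps}Z^{1/2-4/7})$. The other
terms have $\N\fm_2>Z^2$. Put $\fm_2$ in a dyadic range, and fix all variables except
$\fc_i$ and $\fm_2$. Since $n\nmid2i$ and $C_i\gg Z^2$, the bound \eqref{bil} saves a factor
$Z^{2/3}$. These terms therefore give $O(X^{1+\eps}Z^{1/2-2/3})$.
\end{proof}

Now fix $\fm_0=\fm_2^2\fm_3$ and a range $\N\fm_1\sim M=X^\nu$, where
\[
\nu\ge\eta/9,\qquad M\N\fm_0\le X^{\nu_0},\qquad\nu_0=1-0.98x.
\]
Write $\E$ for $M^{-1}\sum_{\fm_1}$, which has total mass $O(1)$.

For square-free $\fc_j$, the indicator function of pairwise coprimality is
\[
\sum_{\fd_j\mid\fc_j}h(\fd_1,\dots,\fd_{n-1}),\qquad h=\prod_\fp(-1)^{m_\fp}(1-m_\fp),
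\]
where $m_\fp=\#\{j:\fp\mid\fd_j\}$. The function $h$ vanishes unless $\prod\fd_j$ is
square-full. Hence $\sum|h|\prod\N\fd_j^{-1/2}\ll X^\eps$ over the $\fd_j$ that occur. Put
\[
A_j(\fm_1)=\Bigl(\frac{\N\fd_j}{C_j}\Bigr)^{1/2}\ps{(\fc,\fd_j)=1}
\sy\fc{\fm_0'\fm_1}^jw_j\Bigl(\frac{\N(\fc\fd_j)}{C_j}\Bigr),
\]
with $[\fc\fd_j]$ prescribed by the type. The part of the first sum in \eqref{S23} that we
are considering is then
\begin{equation}\label{holder}
\ll X^\eps\,\N\fm_0^{-1/2}(XM)^{1/2}\max_{\fd_1,\dots,\fd_{n-1}}\E\prod_j|A_j| .
\end{equation}
We apply H\"older's inequality with the exponents $1/\theta_j$. There are three kinds of
factors.

If $\theta_j<\eps$, we use the trivial bound $A_j\ll X^\eps$.

If $\eps\le\theta_j\le1/2$, write $1/(2\theta_j)=k_j+t_j$ with an integer $k_j\ge1$ and
$0\le t_j<1$. Lemma \ref{high} gives
\[
\E|A_j|^{2k}\ll X^{\ell(k\theta_j)+\eps},\qquad
\ell(y)=\max\bigl(0,\ y-\nu,\ (2y-\nu)/3\bigr).
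\]
Interpolating between $k=k_j$ and $k=k_j+1$, we find that
\[
\E|A_j|^{1/\theta_j}\ll X^{\ell_j(\nu)+\eps},\qquad
\ell_j(\nu)=(1-t_j)\,\ell(k_j\theta_j)+t_j\,\ell((k_j+1)\theta_j).
\]

If $\theta_j>1/2$, so that $j=i$, we use Lemma \ref{ms} with $\psi=\rho\chi_{\fm_0'}^i$. Here
$q(\psi)\ll\N\fm_0^{1/2}$, and $\psi\chi_{\fm_1}^i\ne1$ since $\fm_1\neq1$ is prime to
$\fm_0$. Therefore
\begin{equation}\label{long}
(\E|A_i|^{1/\theta_i})^{\theta_i}\ll(\E|A_i|^2)^{1/2}\ll X^\eps\N\fm_0^{1/8}
\ll X^{(\nu_0-\nu)/8+\eps}.
\end{equation}

Altogether, \eqref{holder} is $\ll\N\fm_0^{-1/2}X^{E(\nu)+\eps}$, with an extra factor
$X^{(\nu_0-\nu)/8}$ when $\theta_i>1/2$. Here
\[
E(\nu)=\frac{1+\nu}2+\sum_{\eps\le\theta_j\le1/2}\theta_j\ell_j(\nu).
\]

\begin{lem}\label{exponent}
With $x$ as in \eqref{x}, we have $E(1-x)\le1-x/60$.
\end{lem}

\begin{proof}
Take $\nu=1-x$, and write $y_+=\max(y,0)$. For $y\le1$ we have $\ell(y)=(2y-\nu)_+/3$. Also
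$2k_j\theta_j=1-2t_j\theta_j$ and $1/2<(k_j+1)\theta_j\le1$. It follows that
\[
\theta_j\ell_j=\frac{\theta_jx}3+\frac{e_j}6,\qquad
e_j=2\theta_j(1-t_j)(2t_j\theta_j-x)_+\le(\theta_j-x/2)_+^2 .
\]
Set $e_j=0$ for the indices absent from $E$. Then $E(1-x)\le1-(x-\sum e_j)/6$, and we must
show that $\sum e_j\le9x/10$. Since $(\theta-x/2)_+^2/\theta$ is non-decreasing in $\theta$,
\[
\frac{e_j}{\theta_jx}\le\frac14,\ \frac23,\ \frac98\qquad\text{when}\qquad
\theta_j\le x,\ \frac{3x}2,\ 2x\quad\text{respectively}.
\]

In the first case of \eqref{x} we have $\theta_i\le2x$ and $\theta_l\le3x/2$. If
$\theta_i>1/2$, then $\sum e_j\le2x/3$. Otherwise
$\sum e_j\le\frac98\theta_ix+\frac23(1-\theta_i)x\le\frac{43}{48}x$.

In the other two cases $\theta_l\le x$, so $\sum_{j\ne i}e_j\le(1-\theta_i)x/4$. This settles
the third case, in which $e_i=0$. In the second case put $\theta=\theta_i$. We need
$e_i\le(13/20+\theta/4)x$. As $x\ge\theta/3$ and $e_i$ is non-increasing in $x$, we may
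take $x=\theta/3$. If $\theta\le1/4$, then $e_i\le25\theta^2/36\le13\theta/60$. If
$1/4<\theta\le1/2$, then $k_i=1$ and $e_i=(4\theta-1)(1-7\theta/3)_+$. The required
inequality follows from $565\theta^2-367\theta+60>0$, which holds because the discriminant
is $-911$.
\end{proof}

Each $\ell_j$ is non-increasing in $\nu$, so $E(\nu_0)\le E(1-x)+x/100\le1-x/150$. At $\nu=0$
we have $\ell_j=1/2$. Thus $E(0)\le1$, and $E(0)+\nu_0/8\le7/8$ if $\theta_i>1/2$. The total
exponent, with or without the extra factor from \eqref{long}, is a convex function of $\nu$.
On $[\eta/9,\nu_0]$ it is therefore at most $1-\nu x/150\le1-\eta^2/1350$. Summing over $M$,
$\fm_0$ and the boxes, and recalling Lemma \ref{small}, we obtain
\begin{equation}\label{S2}
S_2\ll X^{1-\eta^2/1350+\eps}.
\end{equation}

\subsection{Estimate of $S_3$}
Put $T(\fm)=\langle W(\chi)\bar\chi(\fm)\rangle$. Let $j\notin\{i,n-i\}$, and fix all
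variables except $\fc_i$ and $\fc_j$. By \eqref{root}, what remains is a bilinear form with
kernel $(\fc_i/\fc_j)^{i+j}$, and this kernel also imposes $(\fc_i,\fc_j)=1$. So
\eqref{bil} gives, for every $\fm$,
\begin{equation}\label{pair}
T(\fm)\ll X^{1-\frac12\min(\theta_j,\,(\theta_i+\theta_j)/3)+\eps}.
\end{equation}

\begin{lem}\label{short}
For every box and $\N\fm\le X^\eta$, we have $T(\fm)\ll X^{1-\eta}$.
\end{lem}

\begin{proof}
By \eqref{pair} we may assume that $\theta_j<4\eta$ for all $j\notin\{i,n-i\}$. Then
$\theta_i>2/5$. Fix the corresponding $\fc_j$. The summand now equals
$g_i(\fc_i)\psi(\fc_i)b(\fc_{n-i})$ times the weights, where $b$ is bounded,
\[
\psi=\chi_{\fm'}^{-i}\prod_{j\ne i,n-i}\chi_{\fc_j}^{i+j},
\]
and $\fc_i$ is prime to $\fm$ and to the fixed $\fc_j$. Remove $(\fc_i,\fc_{n-i})=1$ by
M\"obius inversion over $\fd$. The terms with $\N\fd>X^{4\eta}$ give $O(X^{1-4\eta+\eps})$.
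In the others, write $\fc_i=\fd\fc$, use \eqref{root}, and apply Proposition \ref{gauss} to
the sum over $\fc$. Its length is $\gg X^{1/3}$, and its character has conductor norm
$\ll X^{4n\eta}$. These terms give $O(X^{1-1/(18n)+n\eta+\eps})$, which is acceptable.
\end{proof}

Thus the terms of the second sum in \eqref{S23} with $\N\fm\le X^\eta$ contribute
$O(X^{1-\eta/2})$. If $x=\eta$, there are no other terms. Otherwise, by \eqref{x}, one of
the following cases occurs.

\medskip
\emph{Case 1: $x=\min(\theta_l,(\theta_i+\theta_l)/3)$ and $l\ne n-i$.} Here \eqref{pair}
gives $T(\fm)\ll X^{1-x/2+\eps}$. Summing over $\N\fm\le X^{0.995x}$, we get
$O(X^{1-x/400+\eps})$.

\medskip
\emph{Case 2: $x=\min(\theta_l,(\theta_i+\theta_l)/3)$ and $l=n-i$.} By Lemma \ref{small},
only the ranges $\N\fm_1\sim M$ with $Z\le M\le X^x$ remain. Note that $M\ll C_l\le C_i$. Fix
$\fm_0$ and all $\fc_j$ with $j\ne i,l$. Then $W(\chi)$ is a function of $\fc_i$ times a
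function of $\fc_l$. Remove $(\fc_i,\fc_l)=1$ by M\"obius inversion over $\fd$, apply the
Cauchy-Schwarz inequality in $\fm_1$, and use Lemma \ref{ls} on both factors. After summing
over the fixed $\fc_j$, the result is
\[
\ll\frac{X^{1+\eps}}{C_iC_l(M\N\fm_0)^{1/2}}\sum_{\N\fd\le2C_l}
\frac{\bigl(C_iC_l\Delta(M,C_i)\Delta(M,C_l)\bigr)^{1/2}}{\N\fd}
\ll\frac{X^{1+\eps}}{M^{1/6}\N\fm_0^{1/2}},
\]
because $\Delta(M,C)\ll CM^{1/3}$ for $M\ll C$. The total is $O(X^{1+\eps}Z^{-1/6})$.

\medskip
\emph{Case 3: $x=\theta_i/3>\theta_l$ and $\theta_i\le1/2$.} The $\theta_j$ with
$j\notin\{i,n-i\}$ are less than $x$, and their sum is at least $1/3$. So some set $J$ of
these indices has $x\le\sum_{j\in J}\theta_j\le2x$. Put $B=\prod_{j\in J}C_j$, and fix the
$\fc_j$ with $j\notin J\cup\{i\}$. We are left with a bilinear form in $\fc_i$ and the tuple
$(\fc_j)_{j\in J}$, with kernel $\prod_{j\in J}(\fc_j/\fc_i)^{i+j}$.

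The exponents $i+j$ are distinct and non-zero modulo $n$. Distinct tuples therefore give
distinct characters of $\fc_i$, each with conductor norm $O(B)$. Apply the Cauchy-Schwarz
inequality in $\fc_i$, and extend its range smoothly to all of $I$. By \eqref{poisson}, each
pair of distinct tuples contributes $O(B^{1+\eps})$. The square of the form is thus
$\ll X^\eps C_i(C_iB+B^3)$, and
\[
T(\fm)\ll X^{1+\eps}(B^{-1}+B/C_i)^{1/2}\ll X^{1-x/2+\eps}.
\]
We conclude as in Case 1.

\medskip
Since $x\ge\eta$ on every box, we have shown that
\begin{equation}\label{S3}
S_3\ll X^{1-\eta/400+\eps}.
\end{equation}

\subsection{Collecting the estimates}
Theorem \ref{thm:first} follows from \eqref{S1}, \eqref{S2} and \eqref{S3}, because
$\eta^2/1350>10^{-7}n^{-4}$.\qed

\section{Mollified Moments}

From now on $n\ge3$ may be even. For a positive proportion of $\sF(X)$, the factor $\fc_1$
in \eqref{family} carries all but a small power of the conductor. So the following uniform
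statement will suffice.

\begin{prop}\label{uniform}
There is $\gamma>0$ with the following property. Let $C$ be large, and let $\psi$ be a Hecke
character of conductor $\ff$ with $\N\ff\le C^\gamma$. Let $\mathscr C$ be the set of
square-free $\fc\in I$ with $(\fc,\ff)=1$, $[\fc]=1$ and $C/2\le\N\fc\le2C$. Then, uniformly
in $\psi$,
\[
\#\{\fc\in\mathscr C:L(1/2,\psi\chi_\fc)\ne0\}\gg C\prod_{\fp\mid\ff}(1-\N\fp^{-1})^2 .
\]
\end{prop}

For $\fc\in\mathscr C$ and $\chi=\psi\chi_\fc$, properties (3), (4) and \eqref{twist} give
\[
q(\chi)=\N(\ff\fc),\qquad\chi(\fm)=\psi(\fm)\sy{\fm'}\fc,\qquad
W(\chi)=\kappa\,g_1(\fc)\psi(\fc)\sy{\ff'}\fc,
\]
with $\kappa$ independent of $\fc$. Let $f$ be a smooth real function that equals $1$ on
$(-\infty,\gamma/2]$ and $0$ on $[\gamma,\infty)$. Our mollifier is
\[
\mathcal M(\chi)=\sum_\fh\frac{\mu(\fh)\chi(\fh)}{\N\fh^{1/2}}f_\fh,\qquad
f_\fh=f\Bigl(\frac{\log\N\fh}{\log C}\Bigr).
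\]
By the Cauchy-Schwarz inequality, Proposition \ref{uniform} follows from the two estimates
\begin{align}
\Bigl|\sum_{\fc\in\mathscr C}\omega(\N\fc/C)L(1/2,\chi)\mathcal M(\chi)\Bigr|
&\gg C\prod_{\fp\mid\ff}(1-\N\fp^{-1}),\label{M1}\\
\sum_{\fc\in\mathscr C}\omega(\N\fc/C)|L(1/2,\chi)\mathcal M(\chi)|^2&\ll C.\label{M2}
\end{align}
Below, $\gamma$ is small and fixed. Implied constants may depend on it, except for those
inside exponents.

\subsection{Proof of \eqref{M1}}
Use \eqref{afe} with $Y=C^{1-2\gamma}$. The dual sum may be cut off at $C^{4\gamma}$, and by
Proposition \ref{gauss} it contributes $O(C^{1-1/(6n)+O(\gamma)})$. Next write
\[
P(\chi,Y)\mathcal M(\chi)=\sum_\fn b(\fn)\chi(\fn)\N\fn^{-1/2},\qquad b(\fn)\ll\N\fn^\eps .
\]
This sum may be cut off at $C^{1-\gamma+\eps}$. Detect $[\fc]=1$ by characters $\rho$. By
Lemma \ref{ms} and the Cauchy-Schwarz inequality, the terms with $\rho\chi_{\fn'}\ne1$ give
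$O(C^{1-\gamma/2+\eps})$.

In the remaining terms $\rho=1$ and $\fn'$ is an $n$-th power. Those with
$\N\fn>C^{\gamma/2}$ give $O(C^{1-\gamma/14})$, by \eqref{cube}. For
$1<\N\fn\le C^{\gamma/2}$ we have $b(\fn)\ll C^{-1/8}$, since $\sum_{\fh\mid\fn}\mu(\fh)=0$.
Finally $b(1)=1+O(C^{-1/8})$, and
\[
\ps{(\fc,\ff)=1}\omega(\N\fc/C)\gg C\prod_{\fp\mid\ff}(1-\N\fp^{-1})\gg C^{1-\eps}.
\]
This proves \eqref{M1}.

\subsection{Proof of \eqref{M2}}
Let $\varphi_0\ge0$ be smooth and even, supported in $[-\gamma,\gamma]$, with integral $1$.
Put
\[
\mathcal H(\tau)=\int\varphi_0(y-\tfrac12-\tau)\,P(\chi,C^y)\,dy .
\]
Averaging \eqref{afe} over $Y=C^y$ gives
$L(1/2,\chi)=\mathcal H(0)+W(\chi)\overline{\mathcal H(\tau)}$, where $q(\chi)=C^{1+\tau}$
and $|\tau|\le2\gamma$. Hence
\[
|L(1/2,\chi)|^2\ll\int_{-2\gamma}^{2\gamma}\bigl(|\mathcal H(\tau)|^2+|\mathcal H'(\tau)|^2\bigr)d\tau .
\]
By positivity we may drop the conditions that $\fc$ be square-free and prime to $\ff$. It is
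then enough to bound
\begin{equation}\label{T}
\sum_{\fc\in I,\ [\fc]=1}\omega\Bigl(\frac{\N\fc}C\Bigr)\Bigl|\sum_{\fm,\fh}
\frac{v_\fm\,\mu(\fh)f_\fh\,\psi(\fm\fh)}{\N(\fm\fh)^{1/2}}\sy{\fm'\fh'}\fc\Bigr|^2
\end{equation}
by $O(C)$. Here $v_\fm=\int\varphi(y)V(\N\fm/C^y)\,dy$, and $\varphi$ is any smooth real
function supported in $[\frac12-3\gamma,\frac12+3\gamma]$ with $\varphi^{(k)}\ll_k1$.

Open the square, with variables $\fn=\fm\fh$ and $\tilde\fn=\tilde\fm\tilde\fh$, and detect
$[\fc]=1$ by $\rho$. The sum over $\fc$ is a smooth sum of
$\lambda=\rho\chi_{\fn'}\bar\chi_{\tilde\fn'}$ over the ideals of $I$ prime to
$\fn\tilde\fn$. Let $N$ be the norm of the radical of $\fn'\tilde\fn'$. Write the sum as a
Mellin integral, and move the contour to $\operatorname{Re}z=-k$. We obtain a remainder
$O_k(N(N/C)^k)$, and, if $\lambda=1$, a polar term. The latter is a constant multiple of
$C\prod_{\fp\mid\fn'\tilde\fn'}(1-\N\fp^{-1})$.

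\medskip
\emph{The polar terms.} These occur exactly when $\rho=1$ and $\fn'/\tilde\fn'$ is an $n$-th
power. We treat them like smooth sieve weights, as in \cite[Appendix D]{GT}. Put
$\mathcal L=\log C$. The integral for $V$ on the line $\operatorname{Re}u=1/\mathcal L$, and
Fourier inversion for $e^yf(y)$, give
\[
v_\fm=\int\hat v(t)\N\fm^{-(1+it)/\mathcal L}dt,\qquad
f_\fh=\int\hat f(t)\N\fh^{-(1+it)/\mathcal L}dt,
\]
with $\hat v(t),\hat f(t)\ll_k(1+|t|)^{-k}$ uniformly in $C$. The sum of the polar terms is
thus $O(C)$ times a four-fold integral of an absolutely convergent Euler product. Let
$u,z,\tilde u,\tilde z$ be the four exponents $(1+it)/\mathcal L$, and let $T$ be $2$ plus the
sum of the four values $|t|$. The Euler factors at $S$ are $O(1)$. As $n\ge3$, the others are
\[
1+\frac{|\psi(\fp)|^2}{\N\fp}(\N\fp^{-u}-\N\fp^{-z})(\N\fp^{-\tilde u}-\N\fp^{-\tilde z})
+O(\N\fp^{-3/2}).
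\]
By Mertens' estimates, the absolute values of the middle terms have sum at most
\[
\sum_\fp\N\fp^{-1-2/\mathcal L}\min\bigl(4,(T\log\N\fp/\mathcal L)^2\bigr)\le4\log T+O(1).
\]
So the Euler product is $O(T^4)$, and the polar terms contribute $O(C)$ to \eqref{T}.

\medskip
\emph{The remainders.} Write $\fm=\fa\fr$ and $\tilde\fm=\fb\tilde\fr$. Here $\fa\fb$ is the
product of the primes outside $S$ that divide $\fm\tilde\fm$ exactly once and do not divide
$\fh\tilde\fh$. Insert partitions of unity $\omega(\N\fa/A)\,\omega(\N\fb/B)$. By the decay
of $v$ and our bound for the remainder, the contribution is negligible unless
\[
A\N\fr,\ B\N\tilde\fr\le C^{1/2+4\gamma}\qquad\text{and}\qquad
ABC^{2\gamma}\N(\fr\tilde\fr)^{1/2}\ge C^{1-\gamma},
\]
since $N$ is at most a constant times the left side of the last inequality. These
conditions force
\[
A,B=C^{1/2+O(\gamma)},\qquad\N\fk=C^{O(\gamma)},\qquad\text{where }\fk=\fr\tilde\fr\fh\tilde\fh .
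\]
In particular $\lambda\ne1$, and the remainder is the whole sum over $\fc$.

Fix $\fr,\tilde\fr,\fh,\tilde\fh,\rho$ and the classes of $\fa$ and $\fb$. Then $\fa,\fb$ run
over square-free ideals of $I$ in these classes, prime to each other and to $\fk$. We have
$\lambda=\lambda_0\chi_\fa\bar\chi_\fb$, with a fixed $\lambda_0$ whose conductor $\ff_0$ has
norm $C^{O(\gamma)}$. By \eqref{twist} and (4), $W(\lambda)$ is
$g_1(\fa)\lambda_0(\fa)(\ff_0'/\fa)$ times a function of $\fb$ alone.

Remove the condition that $\fc$ be prime to $\fk$ and to $S$ by M\"obius inversion, and
apply \eqref{poisson}. Since $q(\lambda)=C^{1+O(\gamma)}$, the dual sum has length
$C^{O(\gamma)}$, and $Cq(\lambda)^{-1/2}\N(\fa\fb)^{-1/2}=C^{O(\gamma)}$. The total of the
remainders is therefore at most $C^{O(\gamma)}$ times the largest of a set of sums
\[
\ps{\N\fb\le2B}b_\fb\ps{(\fa,\fq\fb)=1}g_1(\fa)\psi_1(\fa)\,w_\fb(\N\fa/A).
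\]
Here $|b_\fb|\le1$ and $\|w_\fb\|\le1$. The character $\psi_1$ and the ideal $\fq$, a multiple
of its conductor, do not depend on $\fb$, and $\N\fq=C^{O(\gamma)}$.

Remove $(\fa,\fb)=1$ by M\"obius inversion over $\fd$. Estimate the terms with
$\N\fd>C^{\sqrt\gamma}$ trivially. For the others, use \eqref{root} and apply Proposition
\ref{gauss} to the sum over $\fa/\fd$. The remainders contribute
\[
\ll C^{1-\sqrt\gamma+O(\gamma)}+C^{1-\frac1{12n}+O(\sqrt\gamma)}\ll C
\]
if $\gamma$ is small enough. This proves \eqref{M2}, and with it Proposition \ref{uniform}.

\subsection{Proof of Theorem \ref{thm:prop}}
Take $\psi=\prod_{j\ge2}\chi_{\fc_j}^j$, where $\fq=\fc_2\cdots\fc_{n-1}\in I$ is square-free
and $\N\fq\le X^{\gamma/3}$. Apply Proposition \ref{uniform} with $C=X/(2q(\psi))$. The
characters $\psi\chi_\fc$ have order exactly $n$ and lie in $\sF(X)$. They are distinct, by
the uniqueness in \eqref{family}. The number of $\chi\in\sF(X)$ with $L(1/2,\chi)\ne0$ is
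therefore
\[
\gg X\ps{\N\fq\le X^{\gamma/3}}\ \prod_{\fp\mid\fq}\frac{(n-2)(1-\N\fp^{-1})^2}{\N\fp}
\gg X(\log X)^{n-2}.
\]
Comparison with \eqref{count} completes the proof.\qed

\begin{rem}
We have not optimized $\delta$ or $c$. For even $n$, the factor $\fc_{n/2}$ carries a
quadratic character, whose Gauss sums do not oscillate. Proposition \ref{gauss} does not
apply to it, and squares $\fm$ enter the main term. This is why Theorem \ref{thm:first} is
restricted to odd $n$. Both theorems need the roots of unity to lie in $K$, so they say
nothing about Dirichlet characters over $\Q$.
\end{rem}

\end{document}
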